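\documentclass[10pt]{article}
\usepackage[a4paper,total={6.5in,9.6in}]{geometry}
\usepackage[parfill]{parskip}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[explicit]{titlesec}
\usepackage{hyperref}

\titleformat{\section}{\normalfont\bfseries\large\centering}{\S\,\thesection}{0.5em}{#1}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\S\,\thesubsection}{0.5em}{#1.}

\newtheorem{keytheorem}{Theorem}
\renewcommand{\thekeytheorem}{\Alph{keytheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\D}{\mathscr D}
\newcommand{\OO}{\mathscr O}
\newcommand{\Dm}{\mathbf D^{\mathbf 0}}
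\newcommand{\Db}{\mathbf D^{\mathrm b}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\oT}{\overline{\mathcal T}}
\newcommand{\oF}{\overline{\mathcal F}}
\newcommand{\HH}{\mathrm H}
\newcommand{\Std}{\mathsf{Std}}
\newcommand{\cc}{\mathsf c}
\newcommand{\ff}{\mathsf f}
\newcommand{\sg}{\mathsf g}
\newcommand{\hf}{\tfrac12}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\fl}{flmod}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\st}{star}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title{\huge Simple complexes on many flopped curves}
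\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a crepant partial resolution of a du Val or isolated compound du Val
singularity, with any number of exceptional curves. We show that a complex
supported on these curves has no negative self-extensions precisely when, after
mutation, it is a perverse coherent sheaf on a partial contraction that is
non-commutative at finitely many points. Every bounded t-structure is described
in the same way.

Classifications of bricks, spherical objects and silting complexes follow. We go
on to prove that the whole Bridgeland stability manifold is contractible. Hence
the associated affine hyperplane arrangements, which need not be Coxeter, are
\(K(\pi,1)\), and their monodromy on the derived category is faithful.
\end{abstract}

\medskip

A crepant morphism \(\pi:X\to Z\) that collapses a configuration \(C\) of
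rational curves to a point gives rise to two triangulated categories. The kernel
of \(\mathbf R\pi_*\) behaves like a Dynkin diagram of finite type. Its spherical
objects and t-structures are classified \cite{BDL,HaW}, and its stability
manifold is contractible \cite{Del,BT,HiW,HaW}. The larger category
\(\D=\Dm X\subset\Db X\) of all complexes supported on \(C\) behaves like an
affine diagram. Its null root is the class of a point, and since points move in
families, the finiteness behind those results is lost.

Shimpi \cite{Shi} overcame this when \(C\) is irreducible. He classified the
objects of \(\D\) without negative self-extensions, listed the bricks, algebraic
hearts and tilting complexes, and proved that \(\Stab(\D)\) is connected. He
recorded its contractibility as a conjecture, to follow from announced work of
Roberts--Woolf on categories of rank two. We remove the hypothesis on \(C\) from
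these classifications, and prove contractibility in every rank.

\subsection*{Complexes on models}
Throughout, \(Z=\Spec R\) is a complete local du Val singularity or an isolated
compound du Val 3-fold singularity over \(\bbC\), and \(\pi\) is a projective
crepant partial resolution with \(r\) exceptional curves. Van den Bergh
\cite{VdB} gives an equivalence \(\Db X\simeq\Db\Lambda\) with a module-finite
\(R\)-algebra, and so a heart \(H=\fl\Lambda\subset\D\) of finite length modules.
Mutation \cite{Wem,IW} links \(\Lambda\) to a family of algebras \(\Lambda'\),
among them Van den Bergh's algebras of other partial resolutions \(W\to Z\). A
\emph{standard equivalence} is a composite of Van den Bergh's equivalences,
mutation functors and their inverses. A \emph{standard heart} in \(\D\) is the
image of some \(\fl\Lambda'\) under a standard equivalence. Shifts are not
included in either notion.

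With several curves it is possible to be algebraic along some and geometric
along others \cite{ShiT}. Accordingly, a \emph{model} of \(\D\) consists of
\begin{itemize}
\item a standard equivalence \(\D\simeq\Dm W\),
\item the contraction \(\tau:W\to Y\) of some (or none, or all) of the
exceptional curves of \(W\), and
\item for each closed point \(p\in Y\), a standard heart \(K_p\) in the category
\(\D_p\) of complexes supported on \(\tau^{-1}(p)\).
\end{itemize}
The last item makes sense because \(\tau\), completed at \(p\), is a morphism of
the same kind as \(\pi\). If \(\tau^{-1}(p)\) is a point then \(K_p\) is the
extension closure \(\langle\OO_p\rangle\). The \emph{points} of the model are the
closed points of \(Y\), and its \emph{curves} are the exceptional curves not
contracted by \(\tau\).

\begin{keytheorem}[= \ref{thm:order}]\label{A}
A complex \(x\in\D\) satisfies \(\Hom^{<0}(x,x)=0\) if and only if there is a
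model on which
\begin{enumerate}[(c1)]
\item for each curve \(\eta\) there is an integer \(n_\eta\) such that
\(x[-n_\eta]\) is a sheaf at the generic point of \(\eta\), and
\item for each point \(p\) there is an integer \(n_p\) such that
\(\Hom^{<0}(x,K_p[n_p])=\Hom^{<0}(K_p[n_p],x)=0\).
\end{enumerate}
\end{keytheorem}

For irreducible \(C\), the case \(Y=Z\) gives the modules in
\cite{Shi}, and \(Y=W\) gives the two-term complexes and the sums of shifted
zero-dimensional sheaves. Something new happens once two curves \(C_1,C_2\) meet.
For general points \(p\in C_1\) and \(q\in C_2\), the `staircase'
\[
\OO_p\;\oplus\;\OO_{C_1}[1]\;\oplus\;\OO_{C_2}[2]\;\oplus\;\OO_q[2]
\]
has connected support and no negative self-extensions. Yet it has cohomology in
degrees \(0\) and \(-2\) for every standard heart (Lemma~\ref{lem:rank}). So the
method of \cite{HaW,Shi}, which shortens the cohomological spread of a complex by
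tilting, can stall. We keep that method but measure the spread separately at each
point and curve of a model. This allows an induction on \(r\), in which some
curves are contracted and others resolved.

The proof applies to whole hearts. A \emph{perversity} on a model is a choice of
integers \(n_p,n_\eta\) such that \(n_\eta-1\le n_p\le n_\eta\) whenever
\(p\in\eta\). Write \(\Per(n)\) for the category of complexes satisfying (c1) and
(c2) with these integers. This is a version of the perverse coherent sheaves of
Deligne, Bezrukavnikov and Kashiwara \cite{AB,Kas}.

\begin{keytheorem}[= \ref{cor:hearts}]\label{B}
The hearts of bounded t-structures on \(\D\) are exactly the categories
\(\Per(n)\), where \(n\) is a perversity on a model.
\end{keytheorem}

This goes beyond the classifications of tilts of \(H\) in \cite{ShiT}, and of
algebraic hearts for \(r=1\) in \cite{Shi}.

\subsection*{Bricks, spheres, and silting}
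A \emph{brick} is a complex with \(\Hom^{<0}(x,x)=0\) and \(\Hom(x,x)=\bbC\).
Staircases do not occur among bricks, nor among the simples of a finite length
heart.

\begin{keytheorem}[= \ref{cor:bricks}]\label{C}
Up to shift, every brick in \(\D\) is a simple object of a standard heart, or
corresponds to a skyscraper sheaf \(\OO_q\) under a standard equivalence
\(\D\simeq\Dm W\).
\end{keytheorem}

A skyscraper has \(\Ext^1(\OO_q,\OO_q)\neq0\), so spherical objects are of the
first kind. On the minimal resolution of any du Val singularity, every spherical
object of \(\D\) is therefore obtained from a simple \(\Lambda\)-module by shifts
and the affine braid group. This is due to Ishii--Uehara \cite{IU} in type
\(\mathrm A\), and the analogue for the Atiyah flop is due to Keating--Smith
\cite{KS}.

\begin{keytheorem}[= \ref{cor:algebraic}]\label{Dthm}
Every finite length heart of a bounded t-structure on \(\D\) is a shift of a
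standard heart. Every basic silting complex on \(X\) is tilting, and is obtained
from a shift of Van den Bergh's bundle by finitely many mutations in
indecomposable summands.
\end{keytheorem}

\subsection*{The shape of the stability manifold}
The cones of the standard hearts cut out a locally finite arrangement of affine
hyperplanes in \(\bbR^r\). It is a restriction of an affine ADE arrangement, and
in general is not Coxeter \cite{IW}. Write \(\cB\subset\bbC^r\) for its
complexified complement. Bridgeland, Toda and Hirano--Wemyss \cite{BriK,Tod,HiW}
showed that one component of \(\Stab(\D)/\bbC\) is a covering of \(\cB\), with
monodromy given by mutation functors.

\begin{keytheorem}[= \ref{cor:connected}, \ref{thm:contractible}]\label{E}
The manifold \(\Stab(\D)\) of all locally finite stability conditions is
contractible, and is the product of \(\bbC\) with the universal cover of \(\cB\).
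In particular \(\cB\) is a \(K(\pi,1)\), and a loop in \(\cB\) whose monodromy
preserves \(H\) is null-homotopic.
\end{keytheorem}

For flops, the group of closed composites of mutation functors studied in
\cite{HiW} is thus \(\pi_1(\cB)\). For minimal resolutions, the affine ADE braid
groups act faithfully by spherical twists.

For minimal resolutions of type \(\mathrm A\), Ishii--Ueda--Uehara \cite{IUU}
proved that \(\Stab(\D)\) is connected and simply connected. When the arrangement
is Coxeter, \(\cB\) is aspherical by Paolini--Salvetti \cite{PS}; see \cite{Ope}
for arbitrary Artin groups. We use neither result, so asphericity is a
consequence, as it is in the finite type work \cite{QW,AW}. For K3 surfaces,
Fan--Lee--Li \cite{FLL} give a criterion for contractibility of the distinguished
component and announce its verification, and Ouchi \cite{Ouc} shows that
autoequivalences permute the components transitively. Both concern
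2-Calabi--Yau categories with a Mukai lattice of signature \((2,\rho)\), which
\(\D\) is not.

Like Bayer--Bridgeland \cite{BB}, we contract by narrowing the range of phases of
a fixed object. We move the real and imaginary parts of the central charge in
turn, which makes each choice convex. When no move helps, the obstruction lies in
the fibres of a partial contraction, where induction on \(r\) applies.

\section{Alcoves, chambers, and cusps}

For a heart \(K\), we write \(K[a,b]\), \(K[\ge a]\) and \(K[\le b]\) for the
extension closures of the indicated shifts, and \(\HH^i_K\) for cohomology.
Cohomology sheaves are written \(\cH^i\), and \(\coh W\) means coherent sheaves
supported on the exceptional fibre. The \emph{tilt} of \(K\) in a torsion pair
\((T,F)\) is \(\langle F[1],T\rangle\).

\subsection{Standard hearts}
Let \(\delta\in K_0(\D)\) be the class of a point, \(\chi\) the Euler
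characteristic, and \(\Std\) the set of standard hearts. Write
\(\cc(K)\subset\Hom(K_0(\D),\bbR)\) for the cone of functionals that are positive
on all non-zero objects of \(K\). For \(r\ge1\) we import two facts from
\cite{VdB,Wem,IW}. See \cite[\S\S 2--3]{HiW} for an account, and \cite{ShiT} for
the parallel between 3-folds and surfaces.
\begin{enumerate}[(S1)]
\item Standard hearts have finite length and \(r+1\) simples, and \(\Std\) is the
closure of \(\{H\}\) under simple tilts in both directions. The cones \(\cc(K)\)
are the chambers (\emph{alcoves}) cut out of \(\{\theta(\delta)>0\}\) by the
hyperplanes \((\gamma+k\delta)^\perp\). Here \(k\in\bbZ\), and \(\gamma\) runs
through a finite set of non-zero classes with \(\chi(\gamma)=0\). Tilting in a
simple \(S\) crosses the wall \([S]^\perp\). The hyperplanes \(\gamma^\perp\) cut
\(\delta^\perp\) into a simplicial fan \(\Sigma\).
\item If \(K\in\Std\) and \(\chi\) lies in the closure of \(\cc(K)\), then a
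standard equivalence \(\D\simeq\Dm W\) takes \(K\) to Van den Bergh's heart on
\(W\), and \(\delta\) to the class of a point. This heart lies in
\((\coh W)[0,1]\), and the simples killed by \(\chi\) become the sheaves
\(\OO_{C_i}(-1)\) on the \(r\) exceptional curves.
\end{enumerate}
Let \(\Delta\) be the set of primitive classes defining these hyperplanes. It
contains the classes of simples of standard hearts, and lies in finitely many
cosets of \(\bbZ\delta\). Our inductions start at \(r=0\), where \(X=Z\) may be
smooth and \(\Std=\{\fl R\}\).

For a functional \(\theta\), let \(\cT_\theta\) (resp.\ \(\oT_\theta\)) consist
of the objects of \(K\) whose non-zero quotients all have \(\theta>0\) (resp.\
\(\theta\ge0\)). Let \(\cF_\theta\) (resp.\ \(\oF_\theta\)) consist of those
whose non-zero subobjects all have \(\theta<0\) (resp.\ \(\theta\le0\)). Both
\((\cT_\theta,\oF_\theta)\) and \((\oT_\theta,\cF_\theta)\) are torsion pairs
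\cite{BKT}. The subobjects of a given object have finitely many classes, so
membership of \(\cT_\theta\) or \(\cF_\theta\) is open in \(\theta\). Call a
torsion pair in \(K\in\Std\) \emph{standard} if its tilt \(K'\) lies in
\(\Std\cup\Std[1]\). It then equals \((\cT_\theta,\cF_\theta)\) for any
\(\theta\in\cc(K')\).

\begin{lemma}\label{lem:small}
Let \(K'\) be the tilt of \(K\in\Std\) in a torsion pair \((T,F)\), and let
\(r\geq1\).
\begin{enumerate}[(i)]
\item If \(F\subseteq\oF_\theta\) with \(\theta(\delta)>0\), then \(K'\in\Std\),
and \(K'\) is reached by finitely many simple tilts in objects of \(F\). Dually,
if \(T\subseteq\oT_\theta\) with \(\theta(\delta)<0\), then \(K'\in\Std[1]\).
\item If some \(B\in T\) lies in \(\oT_\omega\) for no non-zero
\(\omega\in\delta^\perp\), then \(K'\in\Std\).
\end{enumerate}
\end{lemma}
\begin{proof}
If \(F\ne0\) it contains a simple \(S_1\). Let \(K_1\) be the simple tilt
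containing \(S_1[1]\). Then \(K'\) is the tilt of \(K_1\) with torsion-free class
\(K_1\cap K'[-1]\subseteq F\). Repeating gives standard hearts \(K_1,K_2,\dots\),
all containing \(T\), and the sequence stops only at \(K'\). Each step crosses a
hyperplane \([S_j]^\perp\) with \(S_j\in F\), leaving the side that contains
\(\cc(K)\). So no hyperplane is crossed twice, and no alcove recurs.

In (i) all these hyperplanes meet a fixed segment from \(\cc(K)\) to \(\theta\).
In (ii) all the alcoves meet the polyhedron
\(\{\beta\mid\beta(\delta)=1,\ B\in\oT_\beta\}\), which is compact as its
recession cone is zero. Either way, the sequence stops by local finiteness.
\end{proof}

\subsection{Normalised stability conditions}
We follow \cite{Bri}, writing \(\sigma=(\zeta,P)\) and \(\zeta=\beta+i\omega\).
Put
\[
\cB=\{\zeta\mid\zeta(\delta)=1,\ \zeta(\alpha)\ne0\text{ for all }\alpha\in\Delta\},
\]
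so that \(\beta(\delta)=1\) and \(\omega\in\delta^\perp\). For \(K\in\Std\) and
\(\varphi\in(-1,0)\), the stability conditions with \(\zeta(\delta)=1\) and
\(K\subset P(\varphi,\varphi+1)\) form an open \emph{chart}. It maps
homeomorphically onto the convex set
\(\{\beta-\cot(\pi\varphi)\,\omega\in\cc(K)\}\subset\cB\). Let \(M\) be the union
of all charts; it is a point when \(r=0\). The next lemma is essentially in
\cite{BriK,HiW}, and we include a proof to cover singular surfaces.

\begin{lemma}\label{lem:cover}
The map \(M\to\cB\) is a covering, and \(M\) is a connected component of
\(\{\zeta(\delta)=1\}\subset\Stab(\D)\). For \(\sigma\in M\) and
\(\varphi\in(-1,0)\), the heart \(P(\varphi,\varphi+1]\) is standard.
\end{lemma}
\begin{proof}
The last claim is Lemma~\ref{lem:small}(i), applied to the heart of a chart and
\(\theta=\pm\operatorname{Im}(e^{-i\pi\varphi}\zeta)\). It shows that the
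preimage of each convex set above is a disjoint union of charts. These sets cover
\(\cB\), because the line \(\beta+\bbR\omega\) lies in no hyperplane. So
\(M\to\cB\) is a covering. Hearts related by a simple tilt have overlapping
charts, so \(M\) is connected.

Given \(\alpha\in\Delta\), for generic \(\sigma\in M\) that line crosses
\(\alpha^\perp\) away from the other hyperplanes. Hence
\begin{equation}\label{eq:root}\tag{\(\dagger\)}
\text{some heart \(P(\varphi,\varphi+1]\), \(\varphi\in(-1,0)\), has a simple
(so stable) object of class \(\pm\alpha\).}
\end{equation}
For a stability condition close to such a \(\sigma\), this object has phases in a
short interval, so \(\zeta(\alpha)\ne0\). Thus the closure of \(M\) lies over
\(\cB\), and it equals \(M\) by the covering property.
\end{proof}

A \emph{horizontal leaf} is a connected component of a locus in \(M\) on which
\(\omega\) is fixed. A \emph{vertical leaf} is the same with \(\beta\) fixed.
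Each leaf maps homeomorphically onto a chamber of a real arrangement, so we
regard it as a convex set. In a chart, \(P(>k)\) and \(P(\ge k)\) for
\(k\in\bbZ\) are determined by \(\cT_\omega\) and \(\oT_\omega\), so they are
constant along horizontal leaves. Likewise \(P(>k+\hf)\) and \(P(\ge k+\hf)\) are
constant along vertical leaves. The \emph{shears} \(\beta\mapsto\beta+c\omega\)
preserve horizontal leaves, semistability and the order of phases, and move any
phase in \((k,k+1)\) to any other.

\begin{lemma}\label{lem:slide}
Suppose \(\sigma\in M\), \(u\in P(>-1)\), \(v\in P(<0)\) and \(\Hom(u,v)=0\).
Then somewhere on the horizontal leaf of \(\sigma\) we have \(u\in P(>-\hf)\) and
\(v\in P(<-\hf)\).
\end{lemma}
\begin{proof}
Shear and perturb so that \(u\in P(>-\hf)\) and \(\beta\) lies in an alcove. Put
\(K=P(-\hf,\hf]\). Then \(A=\HH^0_Kv\) lies in \(\cF_\omega\), and
\(\Hom(\HH^0_Ku,A)=\Hom(u,v)=0\). The torsion-free class generated by \(A\) lies
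in \(\cF_{\omega+\epsilon\beta}\) for small \(\epsilon>0\), and its tilt \(K'\)
satisfies \(u\in K'[\ge0]\) and \(v\in K'[\le-1]\). By Lemma~\ref{lem:small}(i),
\(K'\) is reached by simple tilts in objects \(S\) with \(\omega(S)<0\). Moving
\(\beta\) across the wall \([S]^\perp\) pushes the phase of \(S\) below \(-\hf\),
and so realises that tilt within the leaf. We end with \(P(-\hf,\hf]=K'\) and
\(P(-\hf)=0\).
\end{proof}

\subsection{Geometric chambers}
Faces of \(\Sigma\) are taken relatively open. For a maximal face \(\sg\), the
set \(\{\omega\in\sg\}\subset\cB\) is convex. The components of its preimage in
\(M\) are the \emph{geometric chambers}, and their points are \emph{geometric}.

\begin{lemma}\label{lem:geometric}
For each geometric chamber there is a standard equivalence \(\D\simeq\Dm W\)
under which \(-\sg\) is the ample cone and \(P(-1,0]=\coh W\) throughout the
chamber. The identity of \(\Dm X\) occurs in this way. If \(K=P(-\hf,\hf]\) at a
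point of the chamber, \(E\in K\) and \(\omega'\in\overline\sg\), then
\[
E\in\oT_{\omega'}\iff\omega'(\cH^0E)=0,\qquad
E\in\oF_{\omega'}\iff\omega'(\cH^{-1}E)=0 .
\]
\end{lemma}
\begin{proof}
Take \(\beta\in\chi-\sg\) close to \(\chi\), and apply (S2) to \(P(-\hf,\hf]\).
Then \(\sg\) is the cone where all \(\omega(\OO_{C_i}(-1))<0\), so
\(\omega\le0\) on sheaves, with equality only in dimension zero. A sheaf
\(\mathcal G\) with \(\mathcal G[1]\) in the heart is pure, as skyscrapers lie in
the heart too. So the torsion pair formed by shifted sheaves and sheaves is
\((\cT_\omega,\oF_\omega)\), which says \(P(-1,0]=\coh W\). This persists along
horizontal leaves.

Now let \(\beta\) be arbitrary. For all \(\omega\in\sg\) we have
\((\cH^{-1}E)[1]\in\cT_\omega\) and \(\cH^0E\in\oF_\omega\). In the limit they lie
in \(\oT_{\omega'}\) and \(\oF_{\omega'}\), which gives the equivalences.
\end{proof}

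Every pair \((K,\sg)\) occurs here. So for \(E\in K\in\Std\), the conditions
\(E\in\oT_\omega\) and \(E\in\oF_\omega\) each define a closed convex union of
faces of \(\Sigma\).

\begin{lemma}\label{lem:boundary}
Let \(\sigma\in M\) lie in the closure of the chamber of \(W\), and let
\(\tau:W\to Y\) contract the curves killed by \(\omega\).
\begin{enumerate}[(i)]
\item Every skyscraper \(\OO_q\) lies in \(P(0)\). Every non-zero object of
\(P(-1,0)\) is a pure sheaf whose support is not contracted by \(\tau\).
\item Let \(\ff\) be a face in the closure of the face of \(\omega\), and let
\(W\to Y_\ff\) contract the curves killed by \(\ff\). An object has finite
support on \(Y_\ff\) if and only if \(\ff\) kills each of its Harder--Narasimhan
(HN) factors.
\end{enumerate}
\end{lemma}
\begin{proof}
Membership of \(P(0)\) is closed and membership of \(P(-1,0)\) is open, which
gives (i). For geometric stability conditions (ii) is clear, since the HN factors
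are shifts of subquotients of the cohomology sheaves. In general, fix an object
\(x\). For geometric \(\sigma'\) close to \(\sigma\), the \(\sigma'\)-filtration
of \(x\) refines its \(\sigma\)-filtration by \(\sigma\)-semistable objects,
because in a chart only finitely many classes of subobjects are involved. This
gives the `only if' part. Conversely, a \(\sigma\)-semistable object of
non-integer phase is a shifted sheaf, so it is contracted if \(\ff\) kills it.
One of integer phase is an extension of shifted sheaves killed by \(\omega\), so
it is already contracted by \(\tau\).
\end{proof}

\subsection{Restricting to fibres}
Keep this notation, and let \(\ff\) be the face containing \(\omega\). The union
\(\st\ff\) of all faces whose closure contains \(\ff\) is an open convex cone. The
\emph{cusp} \(M_\sigma\) is the connected component through \(\sigma\) of the
locus in \(M\) where the imaginary part lies in \(\st\ff\).

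The complexes with finite support on \(Y\) form the orthogonal sum
\(\bigoplus_p\D_p\). Completion identifies \(\D_p\) with \(\Dm W_p\), where
\(W_p=W\times_Y\Spec\widehat\OO_{Y,p}\). So \(\D_p\) has its own covering
\(M_p\to\cB_p\), and all but finitely many \(M_p\) are points. If \(\omega\ne0\)
then each \(W_p\) has fewer than \(r\) curves.

\begin{proposition}\label{prop:cusp}
Each \(\sigma'\in M_\sigma\) restricts to a point \(\sigma'_p\in M_p\), and
\(P'(0)=\bigoplus_pP'_p(0)\). The resulting map \(M_\sigma\to\prod_pM_p\) is a
surjective Serre fibration.
\end{proposition}
\begin{proof}
Consider the category of objects whose \(\sigma'\)-HN factors are killed by
\(\ff\). By Lemma~\ref{lem:boundary}(ii), it is constant on the closure in
\(M_\sigma\) of each geometric chamber. These closures form a locally finite
cover, so the category is constant on \(M_\sigma\), and equals
\(\bigoplus\D_p\). It is closed under HN factors and contains \(P'(0)\). So
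\(\sigma'\) restricts continuously to each \(\D_p\), and \(P'(0)\) decomposes. On
the chamber of \(W\) the restriction has heart \(\coh W_p\), so it lies in
\(M_p\) by Lemma~\ref{lem:geometric}. By Lemma~\ref{lem:cover} it does so
everywhere.

The cusp covers \(\cB_\ff=\cB\cap\{\operatorname{Im}\zeta\in\st\ff\}\), so
\(\cB_\ff\) maps into \(\prod\cB_p\). The only hyperplanes meeting
\(\{\operatorname{Im}\zeta\in\st\ff\}\) come from classes \(\alpha\in\Delta\)
killed by \(\ff\). For such an \(\alpha\) and generic \(\sigma'\), the object in
\eqref{eq:root} lies in some \(\D_p\) and is simple in a standard heart there. So
\(\alpha\) defines a hyperplane for \(\D_p\). Hence \(\cB_\ff\) is the whole
preimage of \(\prod\cB_p\) in
\(\{\zeta(\delta)=1,\ \operatorname{Im}\zeta\in\st\ff\}\).

Restriction of functionals in \(\delta^\perp\) to the fibres is the quotient by
the span of \(\ff\), so it is surjective on \(\st\ff\). Thus
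\(\cB_\ff\to\prod\cB_p\) is an affine projection of an open set with non-empty
convex fibres, hence a Serre fibration (see (T2) in \S\ref{sec:top}). Finally
\(M_\sigma\to\cB_\ff\times_{\prod\cB_p}\prod M_p\) is a map between connected
coverings of \(\cB_\ff\), so it is a surjective covering.
\end{proof}

The restrictions of \(\sigma\) itself have real central charge. So each
\(K_p=P(0)\cap\D_p\) is a standard heart, and \(\sigma\) gives a model. By
surjectivity, every choice of standard hearts \(K_p\) arises from a point of
\(M_\sigma\).

\section{A census of complexes}

\subsection{Local degrees}
Fix \(\sigma\in M\) with its model, and identify each curve with its generic
point. For \(x\in\D\) put
\begin{align*}
a_p(x)&=\inf\{k\mid\Hom(x,K_p[k])\ne0\},&
a_\eta(x)&=\inf\{k\mid\cH^{-k}(x)_\eta\ne0\},\\
b_p(x)&=\sup\{k\mid\Hom(K_p[k],x)\ne0\},&
b_\eta(x)&=\sup\{k\mid\cH^{-k}(x)_\eta\ne0\}-1 .
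\end{align*}
Off the support of \(x\) we have \(a=+\infty\) and \(b=-\infty\). For a class of
objects, take the infimum of \(a\) and the supremum of \(b\).

\begin{lemma}\label{lem:degrees}
Let \(x\in\D\) and \(k\in\bbZ\).
\begin{enumerate}[(i)]
\item If \(p\in\eta\), then \(a_p(x)\le a_\eta(x)\) and \(b_p(x)\ge b_\eta(x)\),
with equalities for all but finitely many \(p\).
\item \(x\in P(>k)\) if and only if all \(a_p(x)>k\), and \(x\in P(<k)\) if and
only if all \(b_p(x)<k\).
\end{enumerate}
\end{lemma}
\begin{proof}
Take \(q\in W\) on \(\eta\) and over \(p\), so that \(\OO_q\in K_p\). The top
cohomology sheaf of \(x\) at \(q\) maps onto \(\OO_q\), which bounds \(a_p\). The
lowest degree of \(\RHom(\OO_q,x)\) is that of the local cohomology of \(x\), and
there are exact sequences
\[
0\to\HH^1_q(\cH^jx)\to\HH_q^{j+1}(x)\to\HH^0_q(\cH^{j+1}x)\to0 .
\]
The first term is non-zero if \(\cH^j(x)_\eta\ne0\), which bounds \(b_p\).
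Equality holds when \(q\) lies on no other exceptional curve and the cohomology
sheaves are pure at \(q\).

In (ii) the `only if' parts are clear. For the converses it suffices to show that
each non-zero object of \(P(-1,0]\) has a non-zero map to \(P(0)\), and that each
non-zero object of \(P[-1,0)\) receives one from \(P(-1)\). Passing to a quotient
or a subobject, we may assume the object lies in \(P(-1,0)\). It is then a pure
sheaf, and we use \(\OO_q\) for any \(q\) in its support.
\end{proof}

Call \(x_p^*,x_p^!\in\D_p\) \emph{localisations} of \(x\) if, for all
\(z\in\D_p\) and \(k\in\bbZ\),
\[
\Hom^{<k}(x,z)=0\iff\Hom^{<k}(x_p^*,z)=0,\qquad
\Hom^{<k}(z,x)=0\iff\Hom^{<k}(z,x_p^!)=0 .
\]
The vanishing of \(\Hom^{<k}(u^*_p,v^!_p)\) does not depend on which
localisations are chosen. Given \(u,v\in\D\), write \(\cE^j\) for the cohomology
sheaves of \(\cE=\mathbf R\tau_*\mathbf R\mathcal Hom(u,v)\). They are coherent,
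supported in dimension at most one, and zero for \(j\ll0\). There are exact
sequences
\begin{equation}\label{eq:ltg}\tag{\(\ddagger\)}
0\to\HH^1(Y,\cE^{j-1})\to\Hom^j(u,v)\to\HH^0(Y,\cE^j)\to0,
\end{equation}
and \(\cE^j_\eta=0\) for \(j<a_\eta(u)-b_\eta(v)-1\).

\begin{lemma}\label{lem:local}
Localisations exist, and have the following properties.
\begin{enumerate}[(i)]
\item \(\Hom^{<k}(u_p^*,v_p^!)=0\) if and only if \(\cE^j_p=0\) for \(j<k-1\) and
\(\cE_p^{k-1}\) has no non-zero submodule of finite length.
\item If \(\Hom^{<0}(u,v)=0\), and \(b_\eta(v)\le a_\eta(u)\) for every curve
through \(p\), then \(\Hom^{<0}(u_p^*,v_p^!)=0\).
\end{enumerate}
\end{lemma}
\begin{proof}
If \(Y=Z\) take \(x\) itself. Otherwise choose a section \(s\) of an ample bundle
\(\mathscr L\) on \(Y\) that vanishes at \(p\) but along no curve. Let \(x_p^*\)
be the summand over \(p\) of the cone of
\(s:x\otimes\tau^*\mathscr L^{-1}\to x\), and \(x_p^!\) that of the cocone of
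\(s:x\to x\otimes\tau^*\mathscr L\). For \(z\in\D_p\), the complex
\(\RHom(x^*_p,z)\) is the cocone of \(s\) acting on \(\RHom(x,z)\). As \(s\) is
nilpotent on each cohomology group, the two complexes have the same lowest
degree. The same argument applies to \(x^!_p\).

Similarly \(\RHom(u,v^!_p)\) is the cocone of \(s\) on \(\cE_p\). It vanishes in
degrees \(<k\) exactly when \(s\) is bijective on \(\cE_p^j\) for \(j<k-1\) and
injective on \(\cE^{k-1}_p\). With Nakayama's lemma this gives (i). In (ii), the
sheaves \(\cE^j\) with \(j<0\) have no sections by \eqref{eq:ltg}, hence no
finite length subsheaves. For \(j<-1\) they also vanish generically along each
curve through \(p\), so they vanish at \(p\).
\end{proof}

\begin{remark}\label{rem:intrinsic}
The fibres of \(\tau\) are connected, so the \(\D_p\) are the indecomposable
blocks of the category generated by \(P(0)\). The support of \(x\) on \(Y\) is
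detected by \(\Hom^*(x,\D_p)\ne0\), and the supports are the closed subsets of
the exceptional fibre. So the points, the curves, their incidences and (by
Lemma~\ref{lem:degrees}(i)) the functions \(a,b\) depend only on the subcategories
\(K_p\), and not on \(W\). We speak of the points and curves \emph{of} \(\sigma\).

For \(\sigma'\in M_\sigma\), Proposition~\ref{prop:cusp} shows that the points of
\(\sigma'\) are those of the various \(\sigma'_p\). Only finitely many points of
\(\sigma\) are modified. Hence the curves of \(\sigma'\) are the curves of
\(\sigma\), with \(a_\eta,b_\eta\) unchanged, together with the curves of the
\(\sigma'_p\). At the points and curves of \(\sigma'_p\) we have
\(a(x)=a(x_p^*)\) and \(b(x)=b(x_p^!)\).
\end{remark}

\subsection{Separating a torsion pair}
For \(K=H\), the next statement follows from Shimpi's theorem that every tilt has
a non-zero heart cone \cite[Theorem C]{ShiT}. We need it for all standard hearts,
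and give a direct proof.

\begin{proposition}\label{prop:separate}
Let \(r\ge1\). If a torsion pair \((T,F)\) in \(K\in\Std\) is not standard, then
\(T\subseteq\oT_\rho\) and \(F\subseteq\oF_\rho\) for some ray \(\rho\) of
\(\Sigma\).
\end{proposition}
\begin{proof}
It suffices to find, for each \(B\in T\) and \(A\in F\), some \(\theta\ne0\) with
\(B\in\oT_\theta\) and \(A\in\oF_\theta\). Indeed, direct sums and compactness of
the sphere then give one \(\theta\) for all \(B,A\). It lies in \(\delta^\perp\)
by Lemma~\ref{lem:small}(i), and any ray of its face serves by
Lemma~\ref{lem:geometric}.

Let \(T(B)\) be the torsion class generated by \(B\). If it is standard we are
done, so assume it is not. By Lemma~\ref{lem:small}(ii), the cone
\(\{\omega\in\delta^\perp\mid B\in\oT_\omega\}\) is non-zero. Choose \(\omega\) in
a face \(\ff\) of this cone of largest dimension, and \(\beta\in\cc(K)\) with
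\(\beta(\delta)=1\). Let \(\sigma\) be the resulting stability condition with
\(P(-\hf,\hf]=K\). We have \(B\notin\cT_\omega\), since otherwise
\(B\in\cT_{\omega-\epsilon\beta}\) and \(T(B)\) would be standard. So the largest
quotient \(\bigoplus B_p\) of \(B\) in \(P(0)=\bigoplus K_p\) is non-zero. Fix
\(p\) with \(B_p\ne0\).

We claim there is a geometric \(\sigma'\) near \(\sigma\), with the same
\(\beta\), such that \(P'_p(0)\subseteq T(B)\). This is clear if
\(K_p=\langle\OO_p\rangle\), so suppose the fibre has curves. Let
\(B_p\in\oT_{\omega_p}\), where \(\omega_p\) is a functional on \(K_0(\D_p)\)
killing \(\delta\). Extend \(\omega_p\) to some \(\omega'\) that vanishes on the
other fibres. Any quotient of \(B\) killed by \(\omega\) is a quotient of
\(\bigoplus B_p\) in \(P(0)\), so \(B\in\oT_{\omega+\epsilon\omega'}\). By the
choice of \(\ff\), this forces \(\omega_p=0\).

By Lemma~\ref{lem:small}(ii), the torsion class generated by \(B_p\) in \(K_p\)
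is therefore \(\cT_{\beta'}\) for some generic \(\beta'\) with
\(\beta'(\delta)=1\). Extend \(\beta'-\beta|_{\D_p}\) to a generic
\(\omega'\in\delta^\perp\), and give \(\sigma'\) the imaginary part
\(\omega+\epsilon\omega'\). Every non-zero quotient of an object of \(P'_p(0)\)
has \(\beta'\ge\beta>0\). So \(P'_p(0)\subseteq\cT_{\beta'}\subseteq T(B)\), as
claimed.

Take \(W\to Y\) for the chamber of \(\sigma'\). As \(\omega\ne0\) and the
exceptional fibre is connected, some \(q\in W\) over \(p\) lies on a curve
\(\eta\) of \(Y\). Now \(\OO_q\in T(B)\), so \(\Hom^{\le0}(\OO_q,A)=0\).
Lemma~\ref{lem:degrees}(i) for \(\sigma'\) gives \(b_\eta(A)\le-1\), that is,
\(\cH^{-1}(A)_\eta=0\). Let \(\rho\) be the ray of \(\ff\) that kills all curves
of \(W\) except \(\eta\). Then \(A\in\oF_\rho\) by Lemma~\ref{lem:geometric}, and
\(B\in\oT_\rho\).
\end{proof}

\subsection{The induction}
Localising turns one object into two, so we work with pairs of classes
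\(\cU,\cV\subset\D\). Say a model \emph{orders} \((\cU,\cV)\) if
\[
b_p(\cV)\le a_p(\cU)\ \text{ at every point,}\qquad
b_\eta(\cV)<a_\eta(\cU)\ \text{ at every curve.}
\]
For \(\cU=\cV=\{x\}\) these are the conditions (c2) and (c1) of Theorem~\ref{A}.

\begin{theorem}\label{thm:order}
Suppose \(\cU\subset H[\ge-N]\) and \(\cV\subset H[\le N]\) for some \(N\). If
\(\Hom^{<0}(\cU,\cV)=0\), then the model of some \(\sigma\in M\) orders
\((\cU,\cV)\). Conversely, if any model orders \((\cU,\cV)\), then \(\cE^{j}=0\)
for all \(j<0\), \(u\in\cU\) and \(v\in\cV\), and hence
\(\Hom^{<0}(\cU,\cV)=0\).
\end{theorem}

\begin{proof}[Proof of the converse]
We have \(u_p^*\in K_p[\ge a_p(u)]\) and \(v^!_p\in K_p[\le b_p(v)]\), so
\(\Hom^{<0}(u_p^*,v_p^!)=0\). By Lemma~\ref{lem:local}(i), which involves only
\(\tau\), we get \(\cE^j=0\) for \(j<-1\), and \(\cE^{-1}\) has no finite length
subsheaves. The inequalities at the curves show that \(\cE^{-1}\) has finite
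length, so it vanishes too.
\end{proof}

\begin{proof}[Proof that an ordering model exists]
We induct on \(r\). The case \(r=0\) holds because any two non-zero finite length
modules over a local ring admit a non-zero map. For \(r\ge1\), let \(m\) be the
least integer \(\ge-1\) such that some \(\sigma\in M\) has a curve \(\eta\) with
\(b_\eta(\cV)\le a_\eta(\cU)+m\). Moving to the boundary of a geometric chamber,
we may take \(\eta\) to be the only curve of \(\sigma\).

\emph{Step 1: improve the points.} Put \(m'=\max(m,0)\). By
Lemma~\ref{lem:local}(ii), \(\Hom^{<0}(\cU_p^*,\cV_p^![-m'])=0\) for each \(p\),
and these classes are bounded as required by Lemma~\ref{lem:degrees}(ii). By
induction they are ordered by some point of \(M_p\). Proposition~\ref{prop:cusp}
lifts these choices to some \(\sigma'\in M_\sigma\). If \(m=-1\), then
\(\sigma'\) orders \((\cU,\cV)\) by Remark~\ref{rem:intrinsic}.

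Assume \(m\ge0\). A curve of some \(\sigma'_p\) would contradict the minimality
of \(m\), so \(\eta\) is the only curve of \(\sigma'\). Minimality also lets us
shift both classes so that \(a_\eta(\cU)=0\) and \(b_\eta(\cV)=m\). At each point
of \(\sigma'\), Lemma~\ref{lem:degrees}(i) gives
\[
m\le b_p(\cV)\le a_p(\cU)+m\le m .
\]
So \(\cU\subset P'(>-1)\) and \(\cV'=\cV[-m-1]\subset P'(<0)\), by
Lemma~\ref{lem:degrees}(ii).

\emph{Step 2: contract the curve.} Pick \(u_0\in\cU\) and \(v_0\in\cV'\) with
\(a_\eta(u_0)=0\) and \(b_\eta(v_0)=-1\). Their degree zero cohomologies \(E,A\)
in the heart \(P'(-1,0]\) have \(\omega'(E)<0\) and \(\omega'(A)<0\). Since
\(\omega'\) spans a ray of \(\Sigma\), the horizontal leaf of \(\sigma'\) is
bounded modulo \(\bbR\omega'\). So the inequalities
\(\beta(E)\ge0\ge\beta(A)\) cut out a bounded part of it. Hence only finitely
many of the hearts \(K=P(-\hf,\hf]\) on this leaf satisfy \(u_0\in K[\ge0]\) and
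\(v_0\in K[\le-1]\). By Lemma~\ref{lem:slide} applied to direct sums, one of them
does the same for any given finite subsets of \(\cU\) and \(\cV'\). So one of
them works for all objects, and
\[
\cU\subset K[\ge0],\qquad\cV\subset K[\le m].
\]
If \(m=0\), a stability condition with \(P(0)=K\) orders \((\cU,\cV)\).

\emph{Step 3: tilt.} Suppose \(m\ge1\). Then
\(\Hom(\HH^0_Ku,\HH_K^{-m}v)=\Hom^{-m}(u,v)=0\) for all \(u,v\). So, as in
\cite{HaW,Shi}, there is a torsion pair with \(\HH_K^0\cU\subset T\) and
\(\HH_K^{-m}\cV\subset F\), whose tilt \(K'\) satisfies \(\cU\subset K'[\ge0]\)
and \(\cV\subset K'[\le m-1]\).

If the pair is standard, a shift of \(K'\) lies in \((\coh W)[0,1]\) for some
geometric chamber. Every curve of that chamber has
\(b_\eta(\cV)\le a_\eta(\cU)+m-1\). If it is not standard, take the ray \(\rho\)
of Proposition~\ref{prop:separate}, and a geometric stability condition with
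\(P(-\hf,\hf]=K\) and \(\rho\subset\overline\sg\). By Lemma~\ref{lem:geometric},
the curve not killed by \(\rho\) has \(a_\eta(\cU)\ge1\) and
\(b_\eta(\cV)\le m-1\). Both cases contradict the minimality of \(m\).
\end{proof}

\section{Hearts, bricks, and other consequences}

\begin{corollary}\label{cor:hearts}
For each perversity \(n\) on a model, \(\Per(n)\) is the heart of a bounded
t-structure on \(\D\). Every such heart is of this form.
\end{corollary}

\begin{proof}[Proof that perversities give t-structures]
After replacing \(X\) by \(W\), Proposition~\ref{prop:cusp} and
Remark~\ref{rem:intrinsic} let us assume the model comes from some
\(\sigma\in M\). Define \(\cU\) by \(a_p\ge n_p\) and \(a_\eta\ge n_\eta\), and
\(\cV\) by \(b_p\le n_p\) and \(b_\eta\le n_\eta-1\). Both are closed under
extensions, \(\cU\cap\cV=\Per(n)\), and \(\Hom(\cU[1],\cV)=0\) by
Theorem~\ref{thm:order}. As \(n\) is bounded, every object lies in a shift of
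each. It remains to move an arbitrary \(x\) into \(\cV\) by taking finitely many
cones of maps from \(\cU[1]\).

Suppose \(k=b_\eta(x)\ge n_\eta\). For a sufficiently negative line bundle \(e'\)
on the curve \(\eta\subset W\), there is a map \(e'[k+1]\to x\) that is non-zero
at the generic point. Let \(e\to e'\) be the part of the HN filtration with
phases \(>-1\). Its cone lies in \(P(-1)\), so it is supported over finitely many
points of \(\eta\). By Lemma~\ref{lem:degrees} we have \(e[k+1]\in\cU[1]\). The
cone of \(e[k+1]\to x\) has cohomology of smaller total length than \(x\) at
\(\eta\), and is unchanged at the other curves. So we may assume
\(b_\eta(x)\le n_\eta-1\) for all \(\eta\).

Now only finitely many points have \(k=b_p(x)>n_p\). Fix one, and consider the HN
triangle \(x_{>k}\to x\to x_{\le k}\). Each curve through \(p\) has
\(b_\eta(x)<k\), so \(x_{>k}\) vanishes generically along it by
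Lemma~\ref{lem:boundary}. A non-zero summand of \(x_{>k}\) in \(\D_p\) would give
\(b_p(x)>k\). Hence \(p\) is not in the support of \(x_{>k}\). Let
\(z\in K_p[k]\subset\cU[1]\) be the summand at \(p\) of the HN factor of phase
\(k\). Then \(z\to x_{\le k}\) lifts to \(x\), and the cone has \(b_p<k\) and is
unchanged elsewhere. This process terminates.
\end{proof}

\begin{proof}[Proof that there are no others]
Let \(L\) be a bounded heart. Since \(H\) has finitely many simples,
\(H\subset L[-N,N]\) for some \(N\), and so \(L\subset H[-N,N]\). By
Theorem~\ref{thm:order}, some \(\sigma\) orders \((L,L)\). If
\(b_p(L)<k\le a_p(L)\) for an integer \(k\), then \(K_p[k]\) lies in both
\(L[\ge1]\) and \(L[\le0]\), which is absurd. So \(n_p=a_p(L)=b_p(L)\) is an
integer. Each curve lies in the support of some object of \(L\), so
\(n_\eta=a_\eta(L)=b_\eta(L)+1\) is an integer too. By
Lemma~\ref{lem:degrees}(i), \(n\) is a perversity. Then \(L\subseteq\Per(n)\),
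and nested bounded hearts coincide.
\end{proof}

Recall that a perfect complex \(t\) is \emph{silting} if it generates the perfect
complexes and \(\Hom^{>0}(t,t)=0\).

\begin{corollary}\label{cor:algebraic}
Every bounded heart \(L\subset\D\) of finite length is a shift of a standard
heart. Every basic silting complex on \(X\) is, up to shift, the image of some
\(\Lambda'\) under a standard equivalence. In particular it is tilting, and is an
iterated mutation of a shift of Van den Bergh's bundle.
\end{corollary}
\begin{proof}
Keep the notation of the last proof. As \(K_0(\D)\) has finite rank, \(L\) has
finitely many simples, and their sum computes \(a(L)\) and \(b(L)\). At a general
point of a curve we would then have \(a_p(L)=n_\eta\) and \(b_p(L)=n_\eta-1\),
whereas \(a_p(L)=b_p(L)\). So there are no curves, and \(L\) is a shift of the
standard heart \(P(0)\).

A silting complex \(t\) defines a t-structure on the unbounded derived category,
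whose cohomology functor is \(\Hom(t,-)\) with values in \(\End(t)\)-modules
\cite{HKM}. Since \(\D\) consists of the objects with \(\Hom^*(t,x)\) finite
dimensional, this restricts to a bounded t-structure on \(\D\) with finite length
heart. After a shift and a standard equivalence, that heart is \(\fl\Lambda'\).
Then \(\Hom^j(t,S)=0\) for all \(j\ne0\) and all simple \(\Lambda'\)-modules
\(S\). So the minimal complex of projectives representing \(t\) sits in degree
zero, and \(t\cong\Lambda'\).
\end{proof}

\begin{corollary}\label{cor:bricks}
Up to shift, every brick \(x\) is a simple object of a standard heart, or a
skyscraper sheaf for some geometric chamber. In particular
\([x]\in\Delta\cup\{\pm\delta\}\).
\end{corollary}
\begin{proof}
We first show that a shift of \(x\) lies in a standard heart. Let \(\sigma\)
order \((x,x)\). If \(x\) has finite support on \(Y\), then it lies in a shift of
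some \(K_p\subset P(-\hf,\hf]\). Otherwise \(\HH^0(Y,\cE^0)=\bbC\) is spanned by a
section that is non-zero along a curve, so \(\cE^0\) has no finite length
subsheaves. Lemma~\ref{lem:local}(i) gives \(\Hom^{<0}(x_p^*,x_p^![1])=0\) for
all \(p\). By Theorem~\ref{thm:order} and Proposition~\ref{prop:cusp}, there is a
\(\sigma'\) with \(b_q(x)<a_q(x)\) at every point \(q\). So the support of \(x\)
has no isolated points. For \(q\) on a curve \(\eta\) of the support,
\[
a_\eta(x)-1\le b_\eta(x)\le b_q(x)<a_q(x)\le a_\eta(x).
\]
The support is connected, so \(a_q(x)=b_q(x)+1\) has a constant value \(k\) on
it. Then \(x\in P'(k-1,k)\) by Lemma~\ref{lem:degrees}(ii), and \(x[-k]\) lies in
the standard heart \(P'(\epsilon-1,\epsilon]\) for small \(\epsilon>0\).

Next we show, by induction on \(r\), that a shift of \(x\) is simple in \(P(0)\)
for some \(\sigma\in M\). Let \(x\in K\in\Std\); the case \(r=0\) is then clear.
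Let \(T\) be the torsion class generated by \(x\). Every non-zero object of \(T\)
receives a non-zero map from \(x\). As \(\End(x)=\bbC\), it follows that \(x\)
has no proper non-zero subobject lying in \(T\), whether in \(K\) or in the tilt.
In the tilt, all subobjects of \(x\) lie in \(T\), so \(x\) is simple there. This
suffices if \(T\) is standard.

If it is not, Proposition~\ref{prop:separate} gives \(\omega\ne0\) in
\(\delta^\perp\) with \(\cT_\omega\subseteq T\subseteq\oT_\omega\). We have
\(x\notin\cT_\omega\) by Lemma~\ref{lem:small}(i). So the largest subobject of
\(x\) in \(\cT_\omega\) is zero, and \(x\in\oT_\omega\cap\oF_\omega\). Thus \(x\)
lies in a category \(\D_p\) with fewer curves, and we conclude by induction and
Proposition~\ref{prop:cusp}.

Finally, \(x\) remains stable for a nearby geometric stability condition. If its
phase is still zero, it is a skyscraper. Otherwise a shift has phase
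\(\varphi\in(0,1)\), and is simple in the standard heart
\(P(\varphi-1,\varphi]\).
\end{proof}

With the bricks known, the phase gap argument of \cite{Shi} works in any rank.

\begin{corollary}\label{cor:connected}
Every locally finite stability condition on \(\D\) lies in \(\bbC\cdot M\).
\end{corollary}
\begin{proof}
Stable objects are bricks. So their central charges are non-zero elements of
\(\zeta(\Delta\cup\{\pm\delta\})\), a set contained in finitely many arithmetic
progressions of difference \(\zeta(\delta)\). For all but countably many
\(\varphi\), the line \(\bbR e^{i\pi\varphi}\) keeps a distance \(c>0\) from
these non-zero elements. Then \(\operatorname{Im}(e^{-i\pi\varphi}\zeta)\ge c\) on
all non-zero objects of \(P(\varphi,\varphi+1]\), so this heart has finite length.
By Corollary~\ref{cor:algebraic}, after changing \(\varphi\) by an integer it is
some \(K\in\Std\), and \(K\subset P(\varphi,\varphi+1)\). As \(\delta\) is the
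class of an object of \(K\), we may rotate and rescale so that
\(\zeta(\delta)=1\) and \(\varphi\in(-1,0)\). The result lies in a chart.
\end{proof}

\section{Contracting the stability manifold}\label{sec:top}

In this section a map of spaces is called an \emph{equivalence} if it is a weak
homotopy equivalence. We use the nerve theorem and two further facts.
\begin{enumerate}[(T1)]
\item Suppose a map sends each member of an open cover of its source into the
corresponding member of an open cover of its target. If it is an equivalence on
all finite intersections, then it is an equivalence \cite[Corollary 4K.2]{Hat}.
\item If \(E\subseteq N\times\bbR^k\) is open and all fibres of \(E\to N\) are
contractible, then \(E\to N\) is a Serre fibration, and hence an equivalence
\cite[Lemma 2.2]{Wei}.
\end{enumerate}

\begin{lemma}\label{lem:leafwise}
Let \(N\subseteq M\) be an open union of horizontal (or of vertical) leaves. If an
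open set \(N'\subseteq N\) meets each of these leaves in a contractible set, then
\(N'\to N\) is an equivalence.
\end{lemma}
\begin{proof}
Let \(E\) be the space of pairs in \(N\times N'\) lying on a common leaf. Leaves
are convex and \(M\to\cB\) is a covering. So the difference of central charges
embeds \(E\) as an open subset of \(N\times\bbR^r\), and also of
\(N'\times\bbR^r\). Both projections are equivalences by (T2), and as maps to
\(N\) they are homotopic along straight lines.
\end{proof}

\subsection{Narrowing the phases}
Fix \(u,v\in\D\), and consider the open sets
\[
U(s,t)=\{\sigma\in M\mid u\in P(>s),\ v\in P(<t)\}.
\]
Writing \(\varphi^\pm\) for the largest and smallest phases, put
\begin{align*}
U&=U(-1,1),& U'&=U(0,1)\cup U(-1,0),\\
V&=U(-\hf,\hf),& V'&=\{\sigma\in V\mid\varphi^-(u)>\varphi^+(v)\}\subseteq U'.
\end{align*}
We compare \(U'\) with \(U\) by moving first \(\beta\), and then \(\omega\).

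\begin{lemma}\label{lem:horizontal}
Let \(N\) be a cusp, possibly \(M\) itself. If \(\Hom^{<0}(u,v)=0\), then
\(V\cap N\to U\cap N\) is an equivalence. If also \(\Hom(u,v)=0\), then so is
\(V'\cap N\to U'\cap N\).
\end{lemma}
\begin{proof}
Both targets are unions of horizontal leaves. Consider a leaf on which
\(u\in P(>-1)\). The heart \(P(-1,0]\) is constant on it, and \(u\in P(>-\hf)\)
holds exactly when \(\beta>0\) on all non-zero quotients of the degree zero
cohomology of \(u\). This condition is convex, as are its shifts and its duals.
So \(V\) meets each leaf of \(U\) in a convex set, which is non-empty by
Lemma~\ref{lem:slide} for \((u,v[-1])\).

For a leaf \(\ell\subset U(0,1)\), shearing shows that
\[
V'\cap\ell=\{v\in P(<\hf)\}\cap\big((U(\hf,\hf)\cap\ell)+\bbR\omega\big).
\]
This is convex, and non-empty by Lemma~\ref{lem:slide} for \((u[-1],v[-1])\).
Leaves in \(U(-1,0)\) are treated in the same way using \(U(-\hf,-\hf)\). Now
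apply Lemma~\ref{lem:leafwise}.
\end{proof}

Call a cusp \(M_\sigma\) \emph{good} if \(\sigma\) has at least one curve, and all
its curves satisfy \(a_\eta(u)\ge1\) and \(b_\eta(v)\le-1\). By
Remark~\ref{rem:intrinsic} this depends only on the cusp.

\begin{proposition}\label{prop:square}
Let \(r\ge1\) and \(\Hom^{\le0}(u,v)=0\). If \(U'\cap N\to U\cap N\) is an
equivalence for every good cusp \(N\), then \(U'\to U\) is an equivalence.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:horizontal} we may replace \((U,U')\) by \((V,V')\) throughout.
Let \(\Omega\) be the union of \(V'\) and the sets \(V\cap N\), where \(N\) runs
through the good cusps with exactly one curve. A finite intersection of such
cusps is a disjoint union of good cusps. So \(V'\to\Omega\) is an equivalence by
(T1). Since \(V\) is a union of vertical leaves, it remains by
Lemma~\ref{lem:leafwise} to show that \(\Omega\) meets each vertical leaf
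\(\Gamma\subset V\) in a contractible set.

The heart \(K=P(-\hf,\hf]\) is constant on \(\Gamma\). If \(S_j\) (\(j\in J\))
are its simples killed by \(\beta\), then
\[
\Gamma=\{\omega\in\delta^\perp\mid\omega(S_j)>0\text{ for all }j\in J\}.
\]
Put \(B=\HH^0_Ku\oplus\bigoplus_JS_j\) and \(A=\HH^0_Kv\). Then \(\Hom(B,A)=0\),
because \(\Hom(u,v)=0\), \(S_j\in P(\hf)\) and \(A\in P(<\hf)\). Consider the
convex cones
\[
Q=\{\theta\mid B\in\cT_\theta,\ A\in\cF_\theta\},\qquad
Q_0=\{\omega\in\delta^\perp\mid B\in\oT_\omega,\ A\in\oF_\omega\}.
\]
The first is open, and the second is a closed union of faces of \(\Sigma\).

A point of \(\Gamma\) lies in \(V'\) exactly when some \(s\in(-\hf,\hf)\) has
\(\varphi^-(u)>s>\varphi^+(v)\). This says that \(\omega-\tan(\pi s)\beta\in Q\).
So \(V'\cap\Gamma=\pr(Q)\), where \(\pr(\theta)=\theta-\theta(\delta)\beta\).

For a ray \(\rho\) of \(\Sigma\), the convex set \(\Gamma\cap\st\rho\) is
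non-empty exactly when \(\rho\ge0\) on all \(S_j\). It then lies in a single cusp
with one curve. Applying Lemma~\ref{lem:geometric} at a geometric point of
\(\Gamma\cap\st\rho\), we see that this cusp is good exactly when
\(\rho\subset Q_0\). Therefore
\[
\Omega\cap\Gamma=\pr(Q)\ \cup\bigcup_{\rho\subset Q_0}(\Gamma\cap\st\rho),
\]
a finite union of open convex sets. A collection of the sets
\(\Gamma\cap\st\rho\) has a common point exactly when its rays span a face of
\(\Sigma\), and that face lies in \(Q_0\) by convexity. So the nerve of these
sets is the simplicial complex \(\mathsf S=(Q_0\setminus0)/\bbR_{>0}\).

Suppose there is some \(\theta\in Q\). For \(\omega\) in a face
\(\ff\subset Q_0\) we have \(\omega+\epsilon\theta\in Q\), and its projection lies
in \(\Gamma\cap\st\ff\) for small \(\epsilon>0\). So the nerve of the whole cover
is the cone on \(\mathsf S\), which is contractible.

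Suppose instead that \(Q\) is empty. Then the torsion class generated by \(B\) is
not standard, so \(Q_0\ne0\) by Proposition~\ref{prop:separate}. Moreover every
simple \(S\) of \(K\) is a composition factor of \(B\). Otherwise
Lemma~\ref{lem:small}(i) would apply to the functional that is \(-1\) on \(S\)
and zero on the other simples. If \(\pm\omega\in Q_0\), then \(\omega\) kills all
quotients of \(B\), hence all its composition factors, so \(\omega=0\). Thus
\(Q_0\) is a non-zero closed convex cone containing no line, and \(\mathsf S\) is
contractible.
\end{proof}

\subsection{Induction through the cusps}
Proposition~\ref{prop:square} improves either \(u\) or \(v\), but does not say
which. To combine several fibres we need the same one to improve in all of them.
Call \((u,v)\) \emph{admissible} if, whenever all curves of some \(\sigma\in M\)
satisfy \(a_\eta(u)\ge1\), each point \(p\) of \(\sigma\) satisfies
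\[
b_p(v)\ge0\qquad\text{and}\qquad\Hom^{\le-b_p(v)}(u_p^*,v_p^!)=0 .
\]
For such a \(\sigma\), each pair \((u_p^*,v_p^!)\) is admissible in \(\D_p\).
Indeed, any point of \(M_p\) lifts to some \(\sigma'\in M_\sigma\) that agrees
with \(\sigma\) on the other fibres. Remark~\ref{rem:intrinsic} describes the
points and curves of \(\sigma'\), and a localisation of a localisation is again
one.

\begin{proposition}\label{prop:onesided}
If \((u,v)\) is admissible, then \(U(0,c)\to U(-1,c)\) is an equivalence for every
\(c\in\bbZ\).
\end{proposition}
\begin{proof}
We induct on \(r\). If \(r=0\), then \(M\) is a point with \(P(0)=\fl R\). Suppose
\(u\in P(>-1)\) and put \(b=b_p(v)\). Then
\(\Hom(\HH^0u,\HH^{-b}v)=\Hom^{-b}(u,v)=0\) with \(\HH^{-b}v\ne0\). This forces
\(\HH^0u=0\), so the two sets agree.

Let \(r\ge1\), and let \(N=M_\sigma\) be a cusp with at least one curve, all of
whose curves have \(a_\eta(u)\ge1\). Write \(U_p(s,t)\subseteq M_p\) for the sets
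defined by \((u^*_p,v^!_p)\). For integers \(s,t\), Lemma~\ref{lem:degrees}(ii)
and Remark~\ref{rem:intrinsic} show that \(U(s,t)\cap N\) is the preimage of
\(\prod_pU_p(s,t)\) under the fibration of Proposition~\ref{prop:cusp}. So by
induction,
\begin{equation}\label{eq:cusp}\tag{\(\ast\)}
U(0,c)\cap N\to U(-1,c)\cap N\quad\text{is an equivalence for all }c\in\bbZ.
\end{equation}

Suppose \(U(-1,c)\) is non-empty. At one of its points, the standard heart
\(K=P(-\epsilon,1-\epsilon]\) satisfies \(v\in K[\le c-1]\) for small
\(\epsilon>0\). Admissibility, for a stability condition with \(P(0)=K\), gives
\(c\ge1\) and \(\Hom^{\le0}(u,v[1-c])=0\). In particular both sets are empty for
\(c\le0\), and we may induct on \(c\). Consider the inclusions
\[
U(0,c)\ \xrightarrow{\ i\ }\ U(0,c)\cup U(-1,c-1)\ \xrightarrow{\ j\ }\ U(-1,c).
\]
The two sets in the middle meet in \(U(0,c-1)\). So \(i\) is an equivalence by
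(T1) and the case \(c-1\). By the same argument and \eqref{eq:cusp}, both \(i\)
and \(ji\) are equivalences after intersecting with any \(N\) as above, and hence
so is \(j\). Proposition~\ref{prop:square} for \((u,v[1-c])\) now shows that \(j\)
itself is an equivalence.
\end{proof}

\subsection{Back to the first chart}
Let \(g\) be the direct sum of the simples of \(H\). We shall apply the above to
shifts of \(g\). Admissibility comes from the generic rank of a tilting complex,
which is also how \cite{Shi} keeps track of shifts.

\begin{lemma}\label{lem:rank}
For every \(K\in\Std\), standard equivalence \(\D\simeq\Dm W\) and closed point
\(q\in W\), we have \(\HH^0_K(\OO_q)\ne0\). Consequently
\(a_p(g)\le0\le b_p(g)\) at every point of every \(\sigma\in M\), and
\(\Std\cap\Std[k]\) is empty for \(k\ne0\).
\end{lemma}
\begin{proof}
Let \(t\) be the tilting complex on \(W\) that defines \(K\). Standard
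equivalences are built from tilting bundles and tilting modules, so over the
function field of \(Z\) they become Morita equivalences. Hence \(\cH^0(t)\) is
generically non-zero. The minimal free complex representing \(t\) at \(q\)
therefore has a non-zero term in degree zero, so
\(\HH^0_K(\OO_q)=\Hom(t,\OO_q)\ne0\).

In particular \(\OO_q\) lies in neither \(H[\ge1]\) nor \(H[\le-1]\). So
\(\Hom^{\le0}(\OO_q,g)\) and \(\Hom^{\le0}(g,\OO_q)\) are non-zero, and the
inequalities follow because each \(K_p\) contains a skyscraper. Every standard
heart also contains a skyscraper for some geometric chamber, which gives the last
claim.
\end{proof}

\begin{theorem}\label{thm:contractible}
The manifold \(M\) is contractible, and \(\Stab(\D)\cong\bbC\times M\).
\end{theorem}
\begin{proof}
Assume \(r\ge1\), and define the sets \(U(s,t)\) using \(u=v=g\).

For \(k\ge1\) the pair \((g[k],g)\) is admissible. To see this, suppose all curves
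of \(\sigma\) have \(a_\eta(g[k])\ge1\), and let \(p\) be a point. Then
\(b=b_p(g)\ge0\) by Lemma~\ref{lem:rank}, so \(\Hom^{<0}(g[k],g[1-b])=0\). Each
curve through \(p\) has \(b_\eta(g[1-b])\le1\) by Lemma~\ref{lem:degrees}(i). So
Lemma~\ref{lem:local}(ii) gives the required vanishing. By
Proposition~\ref{prop:onesided}, \(U(-k,c)\to U(-k-1,c)\) is an equivalence for
all \(k\ge1\) and \(c\in\bbZ\).

For \(c\ge2\) we have \(\Hom^{\le0}(g,g[1-c])=0\). Since \(a_p(g)\le0\) at every
point, this pair has no good cusps, and \(U(0,c)\) is empty. So
Proposition~\ref{prop:square} says that \(U(-1,c-1)\to U(-1,c)\) is an
equivalence.

Hence \(U(-1,1)\to U(-k,k)\) is an equivalence for all \(k\ge1\), and these open
sets exhaust \(M\). By Lemma~\ref{lem:horizontal}, \(U(-1,1)\) is equivalent to
\(U(-\hf,\hf)\), which is a chart of \(H\) and so is convex. Thus the manifold
\(M\) is weakly contractible, hence contractible.

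The local homeomorphism \(\bbC\times M\to\Stab(\D)\) is surjective by
Corollary~\ref{cor:connected}. An element of \(\bbC\) taking one point of \(M\) to
another acts as an even shift, and so is zero by Lemma~\ref{lem:rank}.
\end{proof}

So \(M\to\cB\) is the universal cover, and \(\cB\) is aspherical. The fibre over a
real point of \(\cc(H)\) is the set of standard hearts with alcove \(\cc(H)\), and
\(\pi_1(\cB)\) acts freely on it. This completes the proof of Theorem~\ref{E}.

\begin{thebibliography}{HKM02}
\small
\bibitem[AB10]{AB} D.~Arinkin and R.~Bezrukavnikov, \emph{Perverse coherent
sheaves}, Mosc. Math. J. 10 (2010).
\bibitem[AW22]{AW} J.~August and M.~Wemyss, \emph{Stability conditions for
contraction algebras}, Forum Math. Sigma 10 (2022).
\bibitem[BB17]{BB} A.~Bayer and T.~Bridgeland, \emph{Derived automorphism groups
of K3 surfaces of Picard rank 1}, Duke Math. J. 166 (2017).
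\bibitem[BDL23]{BDL} A.~Bapat, A.~Deopurkar and A.~Licata, \emph{Spherical objects
and stability conditions on 2-CY quiver categories}, Math. Z. 303 (2023).
\bibitem[BKT14]{BKT} P.~Baumann, J.~Kamnitzer and P.~Tingley, \emph{Affine
Mirkovi\'c--Vilonen polytopes}, Publ. Math. IH\'ES 120 (2014).
\bibitem[Bri07]{Bri} T.~Bridgeland, \emph{Stability conditions on triangulated
categories}, Ann. of Math. 166 (2007).
\bibitem[Bri09]{BriK} T.~Bridgeland, \emph{Stability conditions and Kleinian
singularities}, Int. Math. Res. Not. (2009).
\bibitem[BT11]{BT} C.~Brav and H.~Thomas, \emph{Braid groups and Kleinian
singularities}, Math. Ann. 351 (2011).
\bibitem[Del72]{Del} P.~Deligne, \emph{Les immeubles des groupes de tresses
g\'en\'eralis\'es}, Invent. Math. 17 (1972).
\bibitem[FLL26]{FLL} Y.-W.~Fan, T.-J.~Lee and C.~Li, \emph{Contractibility of
stability spaces of K3 categories I: A convexity criterion}, arXiv:2612.42107.
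\bibitem[Hat02]{Hat} A.~Hatcher, \emph{Algebraic Topology}, Cambridge University
Press, 2002.
\bibitem[HaW24]{HaW} W.~Hara and M.~Wemyss, \emph{Spherical objects in dimensions
two and three}, J. Eur. Math. Soc. (2024), arXiv:2205.11552.
\bibitem[HiW23]{HiW} Y.~Hirano and M.~Wemyss, \emph{Stability conditions for
3-fold flops}, Duke Math. J. 172 (2023).
\bibitem[HKM02]{HKM} M.~Hoshino, Y.~Kato and J.~Miyachi, \emph{On t-structures and
torsion theories induced by compact objects}, J. Pure Appl. Algebra 167 (2002).
\bibitem[IU05]{IU} A.~Ishii and H.~Uehara, \emph{Autoequivalences of derived
categories on the minimal resolutions of \(A_n\)-singularities on surfaces},
J. Differential Geom. 71 (2005).
\bibitem[IUU10]{IUU} A.~Ishii, K.~Ueda and H.~Uehara, \emph{Stability conditions
on \(A_n\)-singularities}, J. Differential Geom. 84 (2010).
\bibitem[IW]{IW} O.~Iyama and M.~Wemyss, \emph{Tits cone intersections and
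applications}, preprint,
\url{https://www.maths.gla.ac.uk/~mwemyss/MainFile_for_web.pdf}.
\bibitem[Kas04]{Kas} M.~Kashiwara, \emph{t-structures on the derived categories of
holonomic \(\mathscr D\)-modules and coherent \(\mathscr O\)-modules}, Mosc.
Math. J. 4 (2004).
\bibitem[KS24]{KS} A.~Keating and I.~Smith, \emph{Symplectomorphisms and spherical
objects in the conifold smoothing}, Compos. Math. 160 (2024).
\bibitem[Ope26]{Ope} OpenAI, \emph{Harmonic heights and the Artin \(K(\pi,1)\)
conjecture}, preprint (2026), \url{github.com/openai/math}.
\bibitem[Ouc26]{Ouc} G.~Ouchi, \emph{Connected components of spaces of stability
conditions on twisted K3 surfaces}, arXiv:2612.44494.
\bibitem[PS21]{PS} G.~Paolini and M.~Salvetti, \emph{Proof of the \(K(\pi,1)\)
conjecture for affine Artin groups}, Invent. Math. 224 (2021).
\bibitem[QW18]{QW} Y.~Qiu and J.~Woolf, \emph{Contractible stability spaces and
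faithful braid group actions}, Geom. Topol. 22 (2018).
\bibitem[Shi25a]{ShiT} P.~Shimpi, \emph{Torsion pairs and 3-fold flops},
arXiv:2502.05146.
\bibitem[Shi25b]{Shi} P.~Shimpi, \emph{Simple complexes on a flopped curve},
arXiv:2508.06437.
\bibitem[Tod08]{Tod} Y.~Toda, \emph{Stability conditions and crepant small
resolutions}, Trans. Amer. Math. Soc. 360 (2008).
\bibitem[VdB04]{VdB} M.~Van den Bergh, \emph{Three-dimensional flops and
noncommutative rings}, Duke Math. J. 122 (2004).
\bibitem[Wei05]{Wei} M.~Weiss, \emph{What does the classifying space of a category
classify?}, Homology Homotopy Appl. 7 (2005).
\bibitem[Wem18]{Wem} M.~Wemyss, \emph{Flops and clusters in the homological
minimal model programme}, Invent. Math. 211 (2018).
\end{thebibliography}

\end{document}
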